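\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\forces}{\Vdash}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\SATP}{\mathsf{SATP}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathbf{p}}
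\newcommand{\fq}{\mathbf{q}}

\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Add}{Add}

\title{The Special Aronszajn Tree Property at $\aleph_{\omega+1}$ and $\square_{\aleph_\omega,\omega}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Assuming two supercompact cardinals with an inaccessible above them, we construct a model in which $\aleph_\omega$ is a strong limit, $\square_{\aleph_\omega,\omega}$ holds, and every tree of size $\aleph_{\omega+1}$ with no chain of size $\aleph_{\omega+1}$ is special. Thus the Special Aronszajn Tree Property can hold at the successor of a singular cardinal. This answers a question of Golshani and Hayut \cite{gh} and a question of Rinot \cite{rinot}. The same model can satisfy $\square_{\omega_1,2}+\SATP(\aleph_1)+\SATP(\aleph_2)$, so the result extends a theorem of Susice \cite{susice}.
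\end{abstract}

\section{Introduction}

Let $\mu$ be an infinite cardinal. A \emph{$\mu^+$-Aronszajn tree} has height $\mu^+$, levels of size at most $\mu$, and no chain of size $\mu^+$. A tree of size $\mu^+$ is \emph{special} if it is a union of $\mu$ antichains. The \emph{Special Aronszajn Tree Property} $\SATP(\mu^+)$ says that $\mu^+$-Aronszajn trees exist and are all special.

Baumgartner, Malitz and Reinhardt \cite{bmr} proved the consistency of $\SATP(\aleph_1)$, and Laver and Shelah \cite{ls} that of $\SATP(\aleph_2)$. Golshani and Hayut \cite{gh} obtained $\SATP(\mu^+)$ for all regular $\mu$ at once. Other work at successors of regular cardinals treats trees with large levels \cite{gs} and adds club stationary reflection \cite{bg}.

These results are related to Schimmerling's square principles \cite{schimmerling}. The principle $\square_{\mu,\nu}$ asks for a sequence $\langle\mathcal{C}_\alpha : \alpha<\mu^+\text{ limit}\rangle$ in which $\mathcal{C}_\alpha$ is a nonempty set of at most $\nu$ clubs in $\alpha$, each of order type at most $\mu$, and $C\cap\beta\in\mathcal{C}_\beta$ whenever $\beta<\alpha$ is a limit point of $C\in\mathcal{C}_\alpha$. A special $\mu^+$-Aronszajn tree exists if and only if $\square_{\mu,\mu}$ holds \cite{jensen}. For uncountable $\mu$, the principle $\square_{\mu,1}$ gives a nonspecial one \cite{ss}. Susice \cite{susice} proved that $\square_{\mu,2}$ is consistent with $\SATP(\mu^+)$ when $\mu$ is regular.

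The consistency proofs above use specializing conditions of size less than $\mu$, and they depend on the regularity of $\mu$. The singular case is left open in \cite{gh}. Ben-David and Shelah \cite{bds} showed that $\SATP(\mu^+)$ fails if $\mu$ is a singular strong limit and $2^\mu=\mu^+$. Rinot \cite[Problem 5]{rinot} asked whether, for singular $\mu$, the existence of a $\mu^+$-Aronszajn tree implies the existence of a $\mu^+$-Souslin tree.

We show that regularity is not needed. Theorem \ref{main} and Corollary \ref{both} give the consistency of
\[
\square_{\omega_1,2}+\SATP(\aleph_1)+\SATP(\aleph_2)+\square_{\aleph_\omega,\omega}+\SATP(\aleph_{\omega+1}),
\]
with $\aleph_\omega$ a strong limit. At $\aleph_{\omega+1}$ we also specialize trees whose levels have size $\aleph_{\omega+1}$. Since a Souslin tree is not special, Rinot's implication fails in this model. Our large cardinal hypothesis is stronger than the one Susice uses at a single cardinal, and the square that we obtain at the singular cardinal has width $\omega$ rather than $2$.

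The model is the intersection of a decreasing sequence of models $N_n$, each of which specializes all branchless trees at the successor of a regular cardinal $\mu_n$. Such intersections go back to Bukovsk\'y \cite{bukovsky} and Dehornoy \cite{dehornoy}. From Hayut and Unger \cite{hu} (see also \cite{bhu}) we take the idea of adding generics along the sequence in order to make the points of the former cofinality $\mu$ nonstationary. Section 3 is a version of the Laver--Shelah iteration, with the anticipation introduced in \cite{gh}. The main new points are Lemma \ref{step}, which extends antichains of $N_n$ to antichains of $N_{n+1}$ without an elementary embedding between these models, and Lemma \ref{special}, which deals with the branches that a tree in the intersection has in each $N_n$.

We use the following conventions. A \emph{tree order} on a subset of a regular cardinal $\kappa$ is a transitive relation $\prec$, contained in the ordinal order, in which the predecessors of each point form a chain. We extend it to all of $\kappa$ by isolated points when convenient. A \emph{branch} is a downward closed chain which is unbounded in $\kappa$. Distinct branches have bounded intersection. Every tree of size $\mu^+$ with no chain of size $\mu^+$ is isomorphic to a branchless tree order on $\mu^+$: write it as a continuous increasing union of downward closed sets of size $\mu$, and list each difference in order of height. For standard facts about lifting embeddings, and for Easton's lemma, see \cite{cummings}.

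\section{The Preparation}

We first isolate properties of a ground model which survive both elementary embeddings and the addition of certain generic clubs. In the following definition $\kappa=\mu^+$, $\lambda=\mu^{++}$ and $S=\{\alpha<\kappa:\cf\alpha=\mu\}$.

\begin{defn}\label{prepared}
Let $B$ be a transitive model of ZFC. In $B$, let $\bD$ be a poset of size $\kappa$ consisting of closed bounded subsets of $\kappa$, ordered by end-extension, in which every condition has extensions with arbitrarily large maximum. Let $\cH\in B$ be a set of functions from $\mu$ to $\bD$. We say that $B$ is \emph{prepared at $(\mu,\bD,\cH)$} if, for every $n<\omega$, the product $\bD^n$ adds no $\mu$-sequences of ordinals and forces the following.
\begin{enumerate}[(P1)]
\item $\mu$ is supercompact and remains so after any $<\mu$-directed closed forcing, $2^\mu=2^\kappa=\lambda$, and $\bD$ is $<\mu$-closed.
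\item Some $<\mu$-closed poset adds an ultrafilter on the ground model subsets of $\kappa$ which contains $S$ and all tails of $\kappa$, and is normal for ground model sequences.
\item After any $\kappa$-c.c.\ forcing of size at most $\kappa$, every tree order on $\kappa$ has at most $\kappa$ branches.
\item If $h,h'\in\cH$ and $\alpha\in S$, then for club many $\nu<\mu$ the conditions $h(\nu),h'(\nu)$ are comparable and $\alpha\notin h(\nu)$. For every dense open $D\subseteq\bD$ there is $h\in\cH$ with $\ran h\subseteq D$.
\end{enumerate}
\end{defn}

This is a first-order property of $(\mu,\bD,\cH)$ in $B$. It passes from $B$ to any $\bD$-generic extension of $B$.

\begin{lem}\label{preparation}
Suppose that $\theta<\mu<\kappa<\lambda$, where $\theta$ is regular and uncountable, $\mu$ and $\kappa$ are supercompact, and $\lambda$ is inaccessible. Then some $<\theta$-closed forcing extension is prepared at a triple $(\mu,\bD,\cH)$.
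\end{lem}

\begin{proof}
After Laver's preparation \cite{laver}, begun above $\theta$, we may assume that $\mu$ is indestructibly supercompact in $V$. Let $V_1$ be an extension by $\Col(\mu,<\kappa)$. We define all our posets in $V_1$, where $2^\mu=\kappa=\mu^+$.

Let $\bD$ consist of all nonempty closed bounded subsets of $\kappa$. Let $\bH$ consist of the functions $h:\mu\to\bD$ such that all $h(\nu)$ have the same maximum, called the top of $h$, and each $\alpha\in S$ is omitted by $h(\nu)$ for club many $\nu$. Put $h'\le h$ if $h'(\nu)$ end-extends $h(\nu)$ for club many $\nu$. Both posets have size $\kappa$.

\begin{claim}\label{H}
Over any extension of $V_1$ with the same $\mu$-sequences, $\bH$ is $<\kappa$-directed closed and its generic filter satisfies (P4).
\end{claim}

\begin{proof}
Compatible conditions are comparable. So for closure it suffices to consider strictly decreasing sequences $\langle h_i:i<\zeta\rangle$ of limit length $\zeta\le\mu$. Let $\delta$ be the supremum of the tops. If $\zeta<\mu$, use $\bigcup_i h_i(\nu)\cup\{\delta\}$ on a club of $\nu$ where the $h_i(\nu)$ form a chain, and use $\{\delta\}$ elsewhere.

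If $\zeta=\mu$, choose $d_\nu\in\bD$ with maximum below $\delta$ which end-extends all $h_i(\nu)$ for $i<\nu$, whenever these form a chain. They do so for club many $\nu$. Thus for each $i$, the set $d_\nu\cup\{\delta+1\}$ end-extends $h_i(\nu)$ for club many $\nu$, and it never contains $\delta$. Hence $\nu\mapsto d_\nu\cup\{\delta+1\}$ is a condition and a lower bound.

Given $h_0$ and a name $\dot D$ for a dense open subset of $\bD$, choose the $h_\nu$ and $d_\nu$ together by recursion, so that $h_{\nu+1}$ forces $d_\nu\in\dot D$ and has top above $\max d_\nu$. The lower bound just described forces that its own range is contained in $\dot D$. The rest of (P4) is immediate.
\end{proof}

Next let $\bM$ be Mitchell's forcing in the following form. A condition is a pair $(a,q)$, where $a\in\bA=\Add(\mu,\lambda)$ and, for $\gamma<\lambda$, $q(\gamma)$ is a nice $\Add(\mu,\gamma+1)$-name for a condition in $\Add(\kappa,1)$. All but at most $\mu$ of these names are trivial. Put $(a',q')\le(a,q)$ if $a'\le a$ and $a'\res(\gamma+1)\forces q'(\gamma)\le q(\gamma)$ for all $\gamma$. Let $\bT$ be the suborder of conditions with $a=\emptyset$.

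We use the following standard facts \cite{mitchell,abraham}. The poset $\bT$ is $<\kappa$-directed closed, and the identity is a projection from $\bA\times\bT$ to $\bM$. The poset $\bM$ is $<\mu$-directed closed and $\lambda$-c.c., preserves $\kappa$, and forces $2^\mu=2^\kappa=\lambda=\kappa^+$. Its quotient by the first $\beta$ coordinates is equivalent to the poset defined in the same way on $[\beta,\lambda)$ in the intermediate model.

Let $B$ be an extension of $V_1$ by $\bH\times\bM$, and let $\cH$ be the $\bH$-generic filter. Fix $n$ and put $\bK=\bH\times\bD^n$. This poset is $<\kappa$-directed closed, so it does not change the definition of $\bM$. We must check the required properties in $V_1[G_\bK\times G_\bM]$.

By Easton's lemma, all $\mu$-sequences of ordinals in this model belong to $V_1[G_\bA]\subseteq B$. Property (P1) follows from the facts above. For (P4), note that in $V_1[G_\bK\times G_\bT]$ the poset $\bD$ is $<\kappa$-closed and $\bA$ is $\kappa$-c.c. So every dense open subset of $\bD$ added by $\bA$ contains one from $V_1[G_\bK\times G_\bT]$. Now apply Claim \ref{H} over the extension by $\bD^n\times\bT$.

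\begin{claim}
Property (P2) holds in $V_1[G_\bK\times G_\bM]$.
\end{claim}

\begin{proof}
First force with $(\bA\times\bT)/G_\bM$. A decreasing sequence of length less than $\mu$ in this quotient lies in $V_1$. Its coordinatewise union is its greatest lower bound both in $\bA\times\bT$ and in $\bM$, and so belongs to $G_\bM$. Thus the quotient is $<\mu$-closed.

Let $k:V\to V'$ witness that $\kappa$ is $\lambda$-supercompact. By absorption \cite[Section 14]{cummings}, in $V'$ the collapse $\Col(\mu,<k(\kappa))$ is equivalent to
\[
\Col(\mu,<\kappa)*(\bK\times\bT)*\Col(\mu,<k(\kappa)).
\]
Forcing with the last factor over $V_1[G_\bK\times G_\bT]$ lifts $k$ to $V_1$. The set $k[G_\bK\times G_\bT]$ belongs to the target model, where it is directed and has size $\mu$. Force with $k(\bK\times\bT)$ below a lower bound for it. These two steps form a $<\mu$-closed forcing, which remains so after adding $G_\bA$. Finally, copy $G_\bA$ to the coordinates $k[\lambda]$ and force with $\Add(\mu,k(\lambda)\setminus k[\lambda])$.

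Now $k$ lifts to $V_1[G_\bK\times G_\bT\times G_\bA]$, and $\kappa$ has cofinality $\mu$ in the target model. So $\{X:\kappa\in k(X)\}$ gives the required ultrafilter.
\end{proof}

The remaining claim is an approximation argument in the style of Mitchell and Unger \cite{mitchell,unger}.

\begin{claim}
Property (P3) holds in $V_1[G_\bK\times G_\bM]$.
\end{claim}

\begin{proof}
Let $\bQ$ be a $\kappa$-c.c.\ poset on a subset of $\kappa$, and let $\dot T$ be a nice $\bQ$-name for a tree order. Both belong to $V_2=V_1[G_\bK][G_\bM\res\beta]$ for some $\beta<\lambda$. In $V_2[G_\bQ]$ the tree has fewer than $\lambda$ branches, so it suffices to show that the rest of $\bM$ adds none. Work in $V_2$, and let $\bM,\bA,\bT$ now denote the posets on $[\beta,\lambda)$. Suppose that $(a^*,q^*,p^*)\in\bM\times\bQ$ forces that $\dot b$ is a branch outside $V_2[G_\bQ]$.

For every $(a,q,p)\le(a^*,q^*,p^*)$ there are $a_0,a_1\le a$, $q'\le_\bT q$, $p'\le p$ and $\eta<\kappa$ such that
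\[
(a_0,q',p')\forces\eta\in\dot b\quad\text{and}\quad(a_1,q',p')\forces\eta\notin\dot b.
\]
Indeed, since $\dot b$ is new, there are $p'\le p$ and extensions $(a_0,q_0),(a_1,q_1)$ of $(a,q)$ which, together with $p'$, disagree about some $\eta$. Make $a_0,a_1$ incompatible at coordinate $\beta$. Let $q'(\gamma)$ name $q_l(\gamma)$ if $a_l\res(\gamma+1)$ is in the generic, and $q(\gamma)$ if neither is.

Apply this repeatedly, decreasing $q$ in $\bT$ from $q^*$, for as long as there is $(a,p)\le(a^*,p^*)$ such that $(a,a,p)$ is incompatible with all triples $(a_0,a_1,p')$ produced so far. These triples form an antichain in $\bA\times\bA\times\bQ$, which is $\kappa$-c.c.\ because $\bA\times\bA$ is $\kappa$-Knaster. So the process stops before $\kappa$.

Let $q_\infty$ be a lower bound of the terms, and let $\delta<\kappa$ be above all the ordinals $\eta$ used. Since $\dot b\cap\delta$ is determined by a single node, some $(a,q,p)\le(a^*,q_\infty,p^*)$ forces it to equal a $\bQ$-name $\tau\in V_2$. Then $(a,a,p)$ is compatible with one of our triples $(a_0,a_1,p')$. Take a common extension of $p,p'$ deciding whether the corresponding $\eta$ is in $\tau$. One of $a\cup a_0$ and $a\cup a_1$ gives a contradiction.
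\end{proof}

This proves Lemma \ref{preparation}.
\end{proof}

\section{Covering Antichains with Anticipation}

In this section we work in a model $B$ prepared at $(\mu,\bD,\cH)$, with $\kappa,\lambda,S$ as in Definition \ref{prepared}. Fix a $\mu$-c.c.\ poset $\bC\subseteq V_\mu$. We add antichains to trees which will exist after forcing with $\bC$.

Consider iterations $\langle\bP_\gamma,\dot\prec_\xi:\gamma\le\lambda,\ \xi<\lambda\rangle$ of the following form. Each $\dot\prec_\xi$ is a nice $\bP_\xi\times\bC$-name for a branchless tree order on $\kappa$. A condition in $\bP_\gamma$ is a set
\[
p\subseteq\gamma\times\mu\times\bC\times\kappa
\]
of size less than $\mu$ such that, for all $\xi<\gamma$:
\begin{enumerate}[(1)]
\item the set $p\res\xi$ of tuples in $p$ with first entry below $\xi$ belongs to $\bP_\xi$;
\item if $(\xi,i,c,y),(\xi,i,d,x)\in p$ and $e\le c,d$, then $(p\res\xi,e)\forces y\not\prec_\xi x$.
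\end{enumerate}
The order is reverse inclusion. We call $\xi$ the \emph{coordinate} and $x$ the \emph{node} of $(\xi,i,d,x)$, and write $\supp p$ for the set of coordinates in $p$.

The union of a directed set of fewer than $\mu$ conditions is a condition. If $q\le p\res\xi$ in $\bP_\xi$, then $q\cup p$ is a condition, so $\bP_\xi$ is a complete subposet of $\bP_\gamma$. For $\gamma<\lambda$ we have $|\bP_\gamma|\le\kappa$.

\begin{lem}\label{cc}
Each $\bP_\gamma$ is $\kappa$-c.c.
\end{lem}

\begin{proof}
Any $\kappa$ conditions of $\bP_\lambda$ lie in a proper initial segment, so assume $\gamma<\lambda$. Let $\bR$ and $\dot U$ witness (P2). For $r\in\bR$, the set $\cF_r=\{X\subseteq\kappa:r\forces X\in\dot U\}$ is a normal filter containing $S$. Every $\cF_r$-positive set belongs to $\cF_{r'}$ for some $r'\le r$.

A \emph{family} in $\bP_\gamma$ is a pair $\fp=(r,\langle p_\alpha:\alpha<\kappa\rangle)$ with $r\in\bR$ and $p_\alpha\in\bP_\gamma$. For indices of this family, ``almost all'' and ``positive'' refer to $\cF_r$. We extend a family by extending $r$ and each $p_\alpha$.

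A family is \emph{rooted} if each tuple belongs to $p_\alpha$ for almost all $\alpha$ or for almost no $\alpha$, and likewise for each coordinate and $\supp p_\alpha$. The tuples and coordinates of the first kind form its \emph{root} and its \emph{support root}. Both have size less than $\mu$.

Every family has a rooted extension. To see this, list all tuples and coordinates in order type at most $\kappa$. For $\alpha\in S$, the part of $p_\alpha\cup\supp p_\alpha$ listed before $\alpha$ is bounded below $\alpha$ in the list. By normality and $\mu^{<\mu}=\mu$, it is constant on a positive set.

A decreasing sequence of fewer than $\mu$ rooted families has a lower bound, obtained by taking a lower bound in $\bR$ and unions in $\bP_\gamma$. It is rooted, and its root and support root are the unions of the earlier ones. Call two rooted families \emph{matched} if they have the same root. We prove the following by induction on $\gamma$.
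\begin{quote}
$(*)_\gamma$ If $\fp^0,\fp^1$ are matched families in $\bP_\gamma$, and $X^0,X^1$ belong to their respective filters, then there are $\alpha\in X^0$ and $\beta\in X^1$ such that $\alpha<\beta$ and $p^0_\alpha,p^1_\beta$ are compatible.
\end{quote}
This implies the chain condition, because a rooted family is matched with itself.

Suppose that $(*)_\xi$ holds for all $\xi<\gamma$, and fix such a $\xi$. Since $\bP_\xi\times\bC$ is $\kappa$-c.c., each $\cF_r$ generates a normal filter in its extensions. For a family $\fp$ in $\bP_\xi$, let $\dot Y(\fp)$ name $\{\alpha:p_\alpha\in\dot G\}$. Let $b(\fp)$ be the Boolean value of ``$\dot Y(\fp)$ is positive.''

By the chain condition, there is a single $X\in\cF_r$ which $\neg b(\fp)$ forces to be disjoint from $\dot Y(\fp)$. Hence $p_\alpha\le b(\fp)$ for almost all $\alpha$. In particular $b(\fp)\ne0$, and $(*)_\xi$ gives $b(\fp^0)\wedge b(\fp^1)\ne0$ for matched families. Also, if almost all $p_\alpha$ extend $q$, then $b(\fp)\le q$. If $\fp$ is rooted, then the conditions containing its root are dense below $b(\fp)$.

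\begin{claim}\label{match}
Let $\fp^0,\fp^1$ be families in $\bP_\xi$. Suppose that some $q\in\bP_\xi$ forces $\dot Z^l$ to be a positive subset of $\dot Y(\fp^l)$ for $l=0,1$. Then there are matched $\fq^l\le\fp^l$ such that $q^l_\alpha\forces\alpha\in\dot Z^l$ for almost all $\alpha$.
\end{claim}

\begin{proof}
For positively many $\alpha$, some common extension of $q$ and $p^0_\alpha$ forces $\alpha\in\dot Z^0$. So there is a rooted $\fq\le\fp^0$ almost all of whose members are such extensions. Choose a condition $q'\le b(\fq)\le q$ containing the root of $\fq$, and repeat the argument with $q',\fp^1,\dot Z^1$. We get a rooted $\fq'\le\fp^1$ whose root contains that of $\fq$, with $b(\fq')\le b(\fq)$.

Now choose a condition below $b(\fq')$ containing the root of $\fq'$. It forces $\dot Y(\fq)$ to be positive, so we can extend $\fq$ in the same way. Alternate between the two sides $\omega$ times and take lower bounds. The resulting roots are equal.
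\end{proof}

\begin{claim}\label{separate}
Let $\fp^0,\fp^1$ be matched families in $\bP_\xi$, and let $x_\alpha,y_\alpha\in[\alpha,\kappa)$ for $\alpha<\kappa$. There are matched $\fq^l\le\fp^l$, and sets $X^l$ in their filters, with the following property. If $\alpha\in X^0$, $\beta\in X^1$ and $y_\alpha<\beta$, then $(q,1_\bC)\forces y_\alpha\not\prec_\xi x_\beta$ for every $q\le q^0_\alpha,q^1_\beta$.
\end{claim}

\begin{proof}
Given $c\in\bC$, we first achieve this with some $c'\le c$ in place of $1_\bC$. Take a generic $G\times L$ below $(b(\fp^0)\wedge b(\fp^1),c)$. Write $Y^l=Y(\fp^l)$ and $\prec$ for $\prec_\xi$. Let
\[
Z=\{z<\kappa:z\prec x_\beta\text{ for positively many }\beta\in Y^1\}.
\]

Suppose first that $Z\subseteq\eta$ for some $\eta<\kappa$. Let $\varphi_0(\alpha)$ say that $\alpha\ge\eta$, and let $\varphi_1(\beta)$ say that $x_\beta$ has no predecessor in $[\eta,\beta)$. By normality, $\varphi_1$ holds for almost all $\beta\in Y^1$.

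Suppose instead that $Z$ is unbounded. The tree is branchless, so $Z$ has two incomparable elements. For one of them, say $z$, positively many $\alpha\in Y^0$ satisfy ``$z<\alpha$ and $z\not\prec y_\alpha$.'' Let this be $\varphi_0(\alpha)$, and let $\varphi_1(\beta)$ say that $z\prec x_\beta$.

In either case $\varphi_l$ holds on a positive subset of $Y^l$. Moreover, in any tree order, $\varphi_0(\alpha)$, $\varphi_1(\beta)$ and $y_\alpha<\beta$ together imply $y_\alpha\not\prec x_\beta$. Since $|\bC|<\kappa$, there is one $c'\le c$ in $L$ such that both sets
\[
Z^l=\{\alpha\in Y^l:c'\text{ forces }\varphi_l(\alpha)\text{ over }B[G]\}
\]
are positive. Some condition in $G$ forces this, and Claim \ref{match} gives the required families for $c'$.

Repeat this argument, each time with $c$ incompatible with all the conditions $c'$ obtained so far, and take lower bounds at limits. As $\bC$ is $\mu$-c.c., after fewer than $\mu$ steps these conditions form a maximal antichain. Intersecting the sets $X^l$ from all the steps proves the claim.
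\end{proof}

We can now prove $(*)_\gamma$. Extend the given matched families in $\omega$ rounds. In each round, first make $|p^l_\alpha|$ constant almost everywhere. For each $\xi$ in both support roots and each $l$, fix fewer than $\mu$ functions which, for almost all $\alpha$, list the nodes $\ge\alpha$ occurring in $p^l_\alpha$ at coordinate $\xi$. Pad the lists with $\alpha$ when necessary. For each such $\xi$ and each pair of functions, one from each side, apply Claim \ref{separate} to the restrictions of the current families to $\xi$, and then restore their tails. There are fewer than $\mu$ applications, and the families remain matched.

Let $\fp^0,\fp^1$ now denote the lower bounds after all rounds, with root $w$ and support roots $s^0,s^1$. Shrink the given sets $X^l$ so that all the lists and all the conclusions of Claim \ref{separate} are valid on them. By normality we may also assume the following for $\alpha\in X^l$: we have $w\subseteq p^l_\alpha$, and every tuple in $p^l_\alpha\setminus w$ with coordinate in $s^l$ has node at least $\alpha$.

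Choose $\alpha\in X^0$ with $\supp p^0_\alpha\cap s^1\subseteq s^0$. Then choose $\beta\in X^1$ above $\alpha$ and all nodes of $p^0_\alpha$, with $\supp p^1_\beta\cap\supp p^0_\alpha\subseteq s^1$. We check by induction on $\xi$ that $p^0_\alpha\cup p^1_\beta$ satisfies (1) and (2). The only pairs in question are
\[
(\xi,i,c,y)\in p^0_\alpha\setminus w\quad\text{and}\quad(\xi,i,d,x)\in p^1_\beta\setminus w.
\]
For these, $\xi\in s^0\cap s^1$ and $\alpha\le y<\beta\le x$. So $x\not\prec_\xi y$ automatically. The pair was listed in some round, so $(p^0_\alpha\cup p^1_\beta)\res\xi$ forces $y\not\prec_\xi x$.
\end{proof}

We choose the names using a device of Baumgartner \cite{baumgartner}. Suppose that a tree order $T$ on $\kappa$ has at most $\kappa$ branches, listed as $\langle b_\beta:\beta<\beta^*\rangle$ with $\beta^*\le\kappa$. If $x$ lies on a branch, let $\iota(x)$ be the least $\beta$ with $x\in b_\beta$. Obtain $T^-$ by deleting each $x$ for which $\iota(x)$ is defined and equals $\iota(y)$ for some predecessor $y$ of $x$. Then $T^-$ is branchless, since an unbounded chain in it would lie in some $b_\beta$ and would be mapped injectively into $\beta+1$ by $\iota$.

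\begin{defn}
An iteration as above is a \emph{covering iteration for $\bC$} if:
\begin{enumerate}[(a)]
\item At odd $\xi$, the order $\prec_\xi$ is the usual order on $\mu$.
\item At even $\xi$, it is $T_\xi^-$, computed in the extension by $\bP_\xi\times\bC$, for some tree order $T_\xi$ in that extension.
\item Every $\bP_\lambda\times\bC$-name for a tree order on $\kappa$ is forced to equal some $\dot T_\xi$.
\end{enumerate}
For $G$ generic for $\bP=\bP_\lambda$, define $\Psi_G:\lambda\to\mu$ as follows. Let $\Psi_G(\xi)$ be the unique $x<\mu$ with $(2\cdot\xi+1,0,1_\bC,x)\in\bigcup G$, or $0$ if there is none.
\end{defn}

Covering iterations exist. By Lemma \ref{cc} and (P3), the tree $T_\xi^-$ is defined at each stage, and $2^\kappa=\lambda$ allows the bookkeeping.

\begin{lem}\label{cover}
Let $\bP$ be a covering iteration for $\bC$, and let $G\times L$ be $\bP\times\bC$-generic. The following hold in $B[G\times L]$.
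\begin{enumerate}[(a)]
\item Every branchless tree order on a subset of $\kappa$ has antichains $\langle A_i:i<\mu\rangle$ such that each antichain of size less than $\mu$ is contained in some $A_i$. In particular, the tree is special.
\item Every tree order on $\kappa$ has at most $\kappa$ branches.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove the conclusion of (a) for each $\prec_\xi$. The sets
\[
A_i=\{x:(\xi,i,c,x)\in\textstyle\bigcup G\text{ for some }c\in L\}
\]
are antichains. Let $a$ be an antichain of size less than $\mu$. Since $\bC$ remains $\mu$-c.c.\ in $B[G]$, the set $a$ has a $\bC$-name $\tau\subseteq\bC\times\kappa$ of size less than $\mu$ which is forced to be an antichain. By closure $\tau\in B$. Some $p\in G\cap\bP_\xi$ forces that $\tau$ has this property. Any condition below $p$ can be extended by $\{\xi\}\times\{i\}\times\tau$, with $i$ not yet used. So $a\subseteq A_i$ for some $i$. This proves (a), since $T_\xi^-=T_\xi$ when $T_\xi$ is branchless.

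For (b), let $b$ be a branch of $T_\xi$ in $B[G\times L]$. As $T_\xi^-$ is special, it contains at most $\mu$ points of $b$. Thus $\iota$ is defined on a tail of $b$, and hence on all of $b$. The first point of $b$ with a given value of $\iota$ belongs to $T^-_\xi$. So $\iota$ takes at most $\mu$ values on $b$, and takes some value $\beta$ unboundedly often. Then $b=b_\beta$.
\end{proof}

\section{Passing to an Inner Model}

Let $B$, $\bC$ and $\bP$ be as in Lemma \ref{cover}. Let $G$ be $\bP$-generic, and put $W=B[G]$. We find another model of the same kind inside $W$. The embedding which connects the two is defined only on $B$.

\begin{defn}\label{stepdef}
A \emph{step} consists of an elementary embedding $j:B\to M$, definable in $W$, and sets $C,\bP',G',K\in W$ with the following properties. We write $\mu',\kappa',\lambda'$ for $j(\mu),j(\kappa),j(\lambda)$.
\begin{enumerate}[(S1)]
\item $M$ is transitive, $j$ has critical point $\mu$, and $|\lambda'|^W=\lambda$. The set $C$ is a $j(\bD)$-generic club over $M$, and $C\cap j[S]=\emptyset$.
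\item Put $B'=M[C]$ and $\bL=\Col(\mu^{+3},<\mu')^M$. Then $\bP'$ is a covering iteration for $\bC\times\bL$ in $B'$, and $G'\times K$ is $\bP'\times\bL$-generic over $B'$.
\item Every element of $M$ is $j(F)(a)$ for some $F\in B$ with domain $\mu^{<\omega}$ and some finite sequence $a$ from $\{\Psi_{G'}(j(\xi)):\xi<\lambda\}$.
\item There is $\psi:\lambda'\to\mu$ in $M$ with $\psi(j(\xi))=\Psi_G(\xi)$ for all $\xi<\lambda$.
\item It is forced over $W$ that the $\bC$-generic $L$ has the following property. Suppose that $T$ is a branchless tree order on a subset of $\kappa'$ in $B'[G'\times K\times L]$. If $X\subseteq\kappa$ belongs to $W[L]$ and $j[X]$ is an antichain of $T$, then $j[X]$ is contained in an antichain of $T$ which belongs to $B'[G'\times K\times L]$.
\end{enumerate}
\end{defn}

Note that $B'$ is prepared at $(\mu',j(\bD),j(\cH))$. Properties (S3) and (S4) will give the Axiom of Choice in the final model. The use of generic values to represent generators, as in (S3), is similar to a device of Gitik and Sharon \cite{gsh}.

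\begin{lem}\label{step}
A step exists.
\end{lem}

\begin{proof}
By (P1), there is a $\lambda$-supercompactness embedding $j^*:W\to W^*$ with critical point $\mu$. Write $B^*,\mu^*,\kappa^*,\lambda^*$ for the images of $B,\mu,\kappa,\lambda$. The model $W^*$ is a $<\mu^*$-closed extension of $B^*$, so $B^*$ is closed under $\lambda$-sequences in $W$. Put $\bL^*=\Col(\mu^{+3},<\mu^*)^{B^*}$. Here $(\mu^{+3})^{B^*}=\lambda^+$.

For $Z\subseteq\mu^*$ with $\mu\in Z$ and $|Z|\le\lambda$, let
\[
Y_Z=\{j^*(F)(a):F\in B\text{ has domain }\mu^{<\omega},\ a\in Z^{<\omega}\}\prec B^*.
\]
This hull contains $\bL^*$ and $\bC=j^*(\bC)\cap V_\mu$. The set $Y_Z\cap\lambda^*$ has size $\lambda$ and is contained in $\sup j^*[\lambda]$.

\emph{The club.} By (P4), the conditions $j^*(h)(\mu)$ for $h\in\cH$ form a chain in $j^*(\bD)$. It has size at most $\lambda$, so it has a lower bound. Force over $W$ below this bound to obtain a club $C^*$. This adds no $\lambda$-sequences.

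Given $\alpha\in S$, choose $h\in\cH$ all of whose values have maximum above $\alpha$. Then $j^*(h)(\mu)$ is an initial segment of $C^*$ which passes $j^*(\alpha)$ and omits it. Thus $C^*\cap j^*[S]=\emptyset$.

A dense open subset of $j^*(\bD)$ in $Y_Z$ has the form $j^*(F)(a)$, where all values of $F$ are dense open in $\bD$. It contains $j^*(\bigcap\ran F)$. By distributivity and (P4), it therefore contains some $j^*(h)(\mu)$, and this condition lies in $Y_Z$. Hence $C^*$ is generic over each $Y_Z$. It follows that
\[
Y_Z[C^*]\prec B^*[C^*]\quad\text{and}\quad Y_Z[C^*]\cap B^*=Y_Z.
\]

\emph{The generators.} The model $B^*[C^*]$ is prepared. Choose in $Y_{\{\mu\}}[C^*]$ a covering iteration $\bP^*$ for $\bC\times\bL^*$. Work in $W[C^*]$, where each $\bP^*_\gamma\times\bL^*$ is $<\lambda^+$-closed. A \emph{task for $Z$} is a $\bP^*\times\bL^*\times\bC$-name for an ordinal below $\mu^*$, of one of the following two kinds.
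\begin{enumerate}[(i)]
\item For an enumeration $\langle r_i:i<\mu^*\rangle\in Y_Z[C^*]$ of a maximal antichain of $\bP^*\times\bL^*$, with repetitions allowed, take the name for the least $i$ such that $r_i$ is in the generic.
\item For a nice name in $Y_Z[C^*]$ for a sequence $\langle A_i:i<\mu^*\rangle$ of subsets of $\kappa^*$, and a nice $\bC$-name $\dot X\in W$ for a subset of $\kappa$, take the name for the least $i$ with $j^*[X]\subseteq A_i$, or for $0$ if there is none.
\end{enumerate}
The names in (ii) exist in $B^*[C^*]$, because $\dot X$ and $j^*\res\kappa$ belong to $B^*$.

By the $\kappa^*$-c.c., the enumerations and nice names in question lie in $H(\lambda^*)^{B^*[C^*]}$, which has size $\lambda^*$ in that model. So there are at most $\lambda$ tasks for $Z$. Each of them is a $\bP^*_\gamma\times\bL^*\times\bC$-name for some $\gamma<\sup j^*[\lambda]$.

Fix in $B$ a bijection $e:\mu\to V_\mu$ and a sequence $\vec a=\langle a_\xi:\xi<\lambda\rangle$ of distinct subsets of $\mu$. The function $u:a_\xi\mapsto\Psi_G(\xi)$ belongs to $V_{\mu^*}^{B^*}$. Let $Z_0=\{\mu,j^*(e)^{-1}(u)\}$. Then $Y_{Z_0}$ contains the function
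\[
\psi^*(\eta)=u\bigl(j^*(\vec a)_\eta\cap\mu\bigr)\qquad(\eta<\lambda^*),
\]
where undefined values are taken to be $0$. It satisfies $\psi^*(j^*(\xi))=\Psi_G(\xi)$.

We build increasing sets $Z_\xi$ of size at most $\lambda$ and decreasing conditions
\[
(p_\xi,d_\xi)\in\bP^*_{2\cdot j^*(\xi)}\times\bL^*\qquad(\xi<\lambda),
\]
taking unions at limits. At stage $\xi$ we are given an ordinal $z\in Z_\xi$, and possibly a task for $Z_\xi$ which is a $\bP^*_{2\cdot j^*(\xi)}\times\bL^*\times\bC$-name. For each $c\in\bC$ in turn, extend our condition within $\bP^*_{2\cdot j^*(\xi)}\times\bL^*$ so that, together with some extension of $c$, it decides the task. This takes at most $\mu$ steps. Add the values decided to $Z_\xi$ to form $Z_{\xi+1}$. The task is now forced to have its value in $Z_{\xi+1}$. Finally add the tuple $(2\cdot j^*(\xi)+1,0,1,z)$, whose coordinate has not yet been used. This gives $(p_{\xi+1},d_{\xi+1})$.

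Let $Z=\bigcup_{\xi<\lambda}Z_\xi$. Every task for $Z$ is a task for some $Z_\xi$, and is eligible at all sufficiently late stages. So by bookkeeping we can treat every task for $Z$ and every $z\in Z$.

\emph{The collapse.} Let $G^*\times K^*$ be $\bP^*\times\bL^*$-generic over $W[C^*]$, containing a lower bound of all the $(p_\xi,d_\xi)$. Let $k:M\to B^*$ be the inverse of the transitive collapse of $Y_Z$, and let $j=k^{-1}\circ(j^*\res B)$. The map $k$ fixes $\mu$ and each element of $V_\mu$. It lifts to $k:M[C]\to B^*[C^*]$, where $C=k^{-1}[C^*]$.

Let $\bP'=k^{-1}(\bP^*)$ and $G'\times K=k^{-1}[G^*\times K^*]$. The tasks of kind (i) ensure that $G'\times K$ is generic over $B'=M[C]$, so $k$ lifts again. We have added no $\lambda$-sequences to $W$, so $Z,C,G',K\in W$. Properties (S1), (S2) and (S4) follow. Property (S3) holds because every $z\in Z$ is $\Psi_{G^*}(j^*(\xi))$ for some $\xi<\lambda$.

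For (S5), take $L$ generic over $W[C^*][G^*\times K^*]$, containing any given condition of $\bC$. Then $k$ lifts to
\[
k:B'[G'\times K\times L]\to B^*[C^*][G^*\times K^*\times L].
\]
Let $T$ and $X$ be as in (S5), and let $\vec A=\langle A_i:i<\mu'\rangle$ be given by Lemma \ref{cover}(a) for $T$. The set $j^*[X]=k[j[X]]$ belongs to the target model. There it is an antichain of $k(T)$ of size less than $\mu^*$. By elementarity, it is contained in a member of $k(\vec A)$. The least index of such a member is the value of a task of kind (ii), so it is $k(i)$ for some $i<\mu'$. Then $j[X]\subseteq A_i$.
\end{proof}

\section{Obtaining $\square_{\aleph_\omega,\omega}$ + $\SATP(\aleph_{\omega+1})$}

\begin{theorem}\label{main}
Suppose that $\theta<\mu<\kappa<\lambda$, where $\theta$ is regular and uncountable, $\mu$ and $\kappa$ are supercompact, and $\lambda$ is inaccessible. Then some generic extension of $V$ has an inner model $N$ of ZFC, with $H(\theta)^N=H(\theta)^V$, in which:
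\begin{enumerate}[(a)]
\item $\theta^{+\omega}$ is a strong limit cardinal;
\item $\square_{\theta^{+\omega},\omega}$ holds;
\item every tree of size $\theta^{+\omega+1}$ with no chain of size $\theta^{+\omega+1}$ is special.
\end{enumerate}
In particular, $N$ satisfies $\SATP(\theta^{+\omega+1})$.
\end{theorem}

We construct $N$ and then prove its properties in a series of lemmas.

Let $B_0$ be given by Lemma \ref{preparation}. Let $\bC_0=\Col(\theta,<\mu)$, let $\bP^0$ be a covering iteration for $\bC_0$, and let $G_0\times K_0$ be $\bP^0\times\bC_0$-generic. Fix in $B_0$ a well-order of $H(\lambda^+)$. Through names, it induces a well-order of $H(\lambda^+)$ in each generic extension by a poset of size at most $\lambda$ that we consider.

By (S3), the embedding of a step is determined by its extender
\[
\{(a,A):a\in(\mu')^{<\omega},\ A\in\mathcal{P}(\mu^{<\omega})^B,\ a\in j(A)\}.
\]
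So by (S1) a step is coded by an element of $H(\lambda^+)^W$, and it makes sense to take the least step. The image of our well-order, together with $C$, induces a well-order of $H((\lambda')^+)^{B'}$. Thus we can continue taking least steps.

We obtain prepared models $B_n$, with associated objects $\mu_n,\kappa_n,\lambda_n,S_n,\bD_n,\bC_n$ and generics $G_n,K_n$. We also obtain maps $j_n:B_n\to B_{n+1}$ and clubs $C_{n+1}$, with $B_{n+1}=j_n(B_n)[C_{n+1}]$. Here $j_n(B_n)$ denotes the model $M$ of the $n$th step, and $\bC_{n+1}$ is the product of $\bC_n$ with the collapse of that step. Put
\[
W_n=B_n[G_n],\qquad N_n=W_n[K_0\times\dots\times K_n],\qquad N=\bigcap_{n<\omega}N_n.
\]
Since $W_{n+1}[K_{n+1}]\subseteq W_n$, induction shows that $K_0\times\dots\times K_n$ is $\bC_n$-generic over $W_n$, and that $N_{n+1}\subseteq N_n$. So Lemma \ref{cover} applies to $N_n$, and (S5) applies to the pair $N_n,N_{n+1}$.

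Let $M_n$ be the transitive model into which $j_{n-1}\circ\dots\circ j_0$ embeds $B_0$ elementarily. Then $B_n$ is a generic extension of $M_n$ by $(\bD_n)^n$. The sequence of steps from stage $n$ on is definable in $W_n$, and $\langle N_m:m\ge n\rangle$ is definable in $N_n$.

Call a sequence $\langle x_n:n<\omega\rangle$ \emph{internal} if $\langle x_m:m\ge n\rangle\in N_n$ for every $n$. An internal sequence of elements of $N$ belongs to $N$. Below, whenever we choose an object in $H(\lambda_n^+)^{N_n}$ at stage $n$, we choose the least one. Sequences defined in this way from parameters in $N$ and from other internal sequences are internal.

\begin{lem}
The direct limit of the structures $(B_n,\in)$ under the maps $j_n$ is well-founded.
\end{lem}

\begin{proof}
We adapt Gaifman's argument for iterated ultrapowers. It suffices to consider ordinals. In $B_0$, call $\alpha$ \emph{bad} if the following can be forced. There are an extension by a finite power of $\bD_0$, a choice of $\bC$, well-order and covering iteration in it, and a generic for that iteration, such that the resulting sequence of least steps has a direct limit which is ill-founded below the image of $\alpha$. This is a first-order property of $\alpha$ and the triple at which $B_0$ is prepared.

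Suppose that $\alpha$ is the least bad ordinal, and consider a sequence witnessing this. Let $\bar M$ and $\bar\alpha$ be the images of $B_0$ and $\alpha$ at stage $m$. For some $m$ there is $\beta<\bar\alpha$ such that the limit is ill-founded below the image of $\beta$. The tail from stage $m$ is the sequence of least steps starting from a generic extension of $\bar M$ of the allowed kind. So $\beta$ is bad in $\bar M$. But by elementarity, $\bar\alpha$ is the least bad ordinal of $\bar M$.
\end{proof}

Let $B_\omega$ be the transitive direct limit, with maps $i_n:B_n\to B_\omega$. Both $B_\omega$ and $\langle i_m:m\ge n\rangle$ are definable in $W_n$, so $B_\omega\subseteq N$. The map $i_n$ has critical point $\mu_n$ and embeds $B_n$ elementarily into a transitive submodel of $B_\omega$. For $n=0$, call this submodel $M_\omega$. Put
\[
\mu_\omega=i_n(\mu_n)=\sup_m\mu_m,\qquad\kappa_\omega=i_n(\kappa_n).
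\]
By (S3), $j_n$ is continuous at limit ordinals whose cofinality in $B_n$ is not $\mu_n$. Hence $i_n$ is continuous at $\kappa_n$ and at limit ordinals of cofinality less than $\mu_n$. In particular,
\begin{equation}\label{cof}
\cf^{N_n}(\kappa_\omega)=\kappa_n.
\end{equation}

\begin{lem}
$N$ is a model of ZFC.
\end{lem}

\begin{proof}
The class $N$ is definable in every $N_n$, so each of its rank-initial segments belongs to $N$. Thus it is transitive, almost universal and closed under the G\"odel operations, and it satisfies ZF.

We first show that ${}^\omega\delta$ can be well-ordered in $N$ for each ordinal $\delta$. Apply (S4) to the step from stage $n+1$, and let $\phi_n$ be the image of the resulting function under $i_{n+2}$. Then $\langle\phi_n:n<\omega\rangle\in N$, and
\[
\phi_n(i_n(\xi))=\Psi_{G_{n+1}}(j_n(\xi))\qquad(\xi<\lambda_n).
\]
In $N$, define partial operations on pairs by
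\[
e_n(F,\langle\xi_1,\dots,\xi_l\rangle)=F(\langle\phi_n(\xi_1),\dots,\phi_n(\xi_l)\rangle).
\]

Let $x\in M_{n+1}$, and write $x=j_n(F)(a)$ as in (S3). We may take $F$ to have values in $M_n$. Then $F\in M_n$, because $(\bD_n)^n$ adds no $\mu_n$-sequences. As $i_{n+1}$ fixes $a$, we have
\[
i_{n+1}(x)=i_n(F)(a)=e_n\bigl(i_n(F,\vec\xi\,)\bigr)
\]
for some $\vec\xi\in\lambda_n^{<\omega}$. By induction, every ordinal has the form $e_{n-1}\circ\dots\circ e_0(i_0(z))$ for some $n<\omega$ and $z\in B_0$.

Given an $\omega$-sequence of ordinals in $N_0$, choose such a pair $(n,z)$ for each term. The sequence $s$ of these pairs lies in $B_0$, since $\bP^0\times\bC_0$ is countably closed. The given sequence is computed from $i_0(s)\in M_\omega$ by a fixed operation definable in $N$. So all the $N_n$ have the same set ${}^\omega\delta$ as $N$, and in $N$ this set is the image of a subset of a member of $M_\omega$. Every member of $M_\omega$ has a well-order in $M_\omega\subseteq N$, so ${}^\omega\delta$ can be well-ordered in $N$.

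Now fix an ordinal $\gamma$ and a regular $\chi>\gamma,\lambda_0$. Propagating a well-order of $H(\chi)^{B_0}$ through the steps, as we did for $H(\lambda^+)$, gives an internal sequence of well-orders of the corresponding sets $H(\chi_n)^{N_n}$. For $X\subseteq\gamma$ in $N$, let $r_X(n)$ be the position of $i_n^{-1}[X]$ in the $n$th well-order. Choose $\delta$ above all these positions.

The map $X\mapsto r_X\res[n,\omega)$ belongs to $N_n$. So the map sending $X$ to the class of $r_X$ in ${}^\omega\delta$ modulo finite changes belongs to $N$. It is injective, since any tail of $\langle i_n^{-1}[X]:n<\omega\rangle$ determines $X$. Therefore the power set of every ordinal can be well-ordered in $N$. Over ZF, this implies the Axiom of Choice.
\end{proof}

\begin{lem}\label{cardinals}
We have $H(\theta)^N=H(\theta)^V$. In $N$, the cardinal $\mu_\omega=\theta^{+\omega}$ is a strong limit, $\kappa_\omega=\mu_\omega^+$, and $\square_{\mu_\omega,\omega}$ holds.
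\end{lem}

\begin{proof}
The model $N_0$ is a $<\theta$-closed extension of $V$, and $V_{\mu_n}^{B_n}\subseteq B_\omega\subseteq N$ for all $n$. This gives the first assertion.

Each $K_n$ belongs to $N$. Each $\mu_n$ is a cardinal in $N_n$, and so in $N$. Hence $\mu_0=\theta^+$ in $N$, and at most three cardinals of $N$ lie strictly between $\mu_n$ and $\mu_{n+1}$. Thus $\mu_\omega=\theta^{+\omega}$. In $N_{n+1}$ we have $2^{\mu_n}\le\mu_{n+1}$, so in $N$ we have $2^{\mu_n}<\kappa_{n+1}<\mu_\omega$.

By \eqref{cof}, the cofinality of $\kappa_\omega$ in $N$ is at least $\mu_\omega$. It is greater, since $\mu_\omega$ is singular in $N$. As $\kappa_\omega$ is the successor of $\mu_\omega$ in $M_\omega\subseteq N$, the same is true in $N$.

Finally, we use the following theorem, which comes from work of D\v{z}amonja--Shelah, Gitik and Cummings--Schimmerling (see \cite{cs,ms}). If a cardinal $\nu$ has countable cofinality and is inaccessible in an inner model which computes $\nu^+$ correctly, then $\square_{\nu,\omega}$ holds. Apply it in $N$ to the inner model $L[A]$, where $A\in M_\omega$ is a set of ordinals coding $H(\kappa_\omega)^{M_\omega}$.
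\end{proof}

The next lemma is the reason for adding the clubs $C_{n+1}$.

\begin{lem}\label{clubs}
Let $\langle E_n:n<\omega\rangle$ be an internal sequence of clubs in $\kappa_\omega$. There is a club $D\subseteq\kappa_\omega$ in $N$ each of whose members belongs to $E_n$ for all but finitely many $n$.
\end{lem}

\begin{proof}
The limit ordinals $\beta<\kappa_n$ with $\sup i_n[\beta]\in E_n$ form a club in $N_n$. By the $\kappa_n$-c.c., it contains a club $E'_n\in B_n$. The sequence of clubs $i_n(E'_n)\cap i_{n+1}(C_{n+1})$ is internal and its terms lie in $N$. So it belongs to $N$. Let $D$ be its intersection.

Let $\alpha\in D$. For all large $n$ we have $\alpha=i_n(\alpha_n)$ with $\alpha_n\in E'_n$. Since $j_n(\alpha_n)\in C_{n+1}$, property (S1) gives $\alpha_n\notin S_n$. Thus $i_n$ is continuous at $\alpha_n$, and $\alpha=\sup i_n[\alpha_n]\in E_n$.
\end{proof}

\begin{lem}\label{special}
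In $N$, every branchless tree order on $\kappa_\omega$ is a union of $\mu_\omega$ antichains.
\end{lem}

\begin{proof}
Let $T\in N$ be such an order, and let $T_n\in N_n$ be its pullback to $\kappa_n$ under $i_n$. Then $j_n$ embeds $T_n$ into $T_{n+1}$. The trees $T_n$ may have branches. We will pass to branchless subtrees in such a way that each node of $T$ is discarded only finitely often.

By Lemma \ref{cover}(b), we can list the branches of $T_n$ in $N_n$ as $\langle b_{n,\gamma}:\gamma<\gamma_n\rangle$, with $\gamma_n\le\kappa_n$. The downward closure $\hat b_{n,\gamma}$ of $i_n[b_{n,\gamma}]$ is a branch of $T$ which belongs to $N_n$. For $\beta<\kappa_\omega$, put
\[
\cB_n(\beta)=\{\hat b_{n,\gamma}:\gamma<\gamma_n,\ i_n(\gamma)<\beta\}.
\]
This set has size at most $\mu_n$ in $N_n$.

\begin{claim}
For $n<\omega$ and $\beta<\kappa_\omega$, there is $\delta<\kappa_\omega$ such that $b\cap b'\subseteq\delta$ whenever $b\in\cB_n(\beta)$, $m>n$, $b'\in\cB_m(\beta)$ and $b\ne b'$.
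\end{claim}

\begin{proof}
For each $m>n$, equation \eqref{cof} in $N_m$ gives $\delta_m<\kappa_\omega$ which contains all intersections of distinct members of $\cB_m(\beta)$. A branch $b$ meets at most one member of $\cB_m(\beta)$ outside $\delta_m$. Indeed, if it met two, the lower of the two meeting points would belong to both. So, apart from the ordinals $\delta_m$, we have at most one intersection to bound for each pair $(b,m)$. In $N_n$ there are at most $\mu_n$ such pairs, and we apply \eqref{cof} again.
\end{proof}

Let $h_n(\beta)$ be the least such $\delta$, and let $E_n$ be the club of limit ordinals closed under $h_n$. The sequence of these clubs is internal. Let $D$ be given by Lemma \ref{clubs}. For $x<\kappa_\omega$, let $\alpha(x)$ be the largest element of $D\cup\{0\}$ which is at most $x$. Say that $x$ is \emph{$n$-old} if it lies on a member of $\cB_n(\alpha(x))$.

\begin{claim}\label{old}
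Each $x<\kappa_\omega$ is $n$-old for only finitely many $n$.
\end{claim}

\begin{proof}
Otherwise $\alpha(x)\in D$, and we can choose $n$ and $b\in\cB_n(\alpha(x))$ with $x\in b$ and $\alpha(x)\in E_n$. Suppose that $m>n$ and $x\in b'\in\cB_m(\alpha(x))$. For some $\beta<\alpha(x)$ we have $b\in\cB_n(\beta)$ and $b'\in\cB_m(\beta)$. Since $x\ge\alpha(x)>h_n(\beta)$, it follows that $b=b'$. Thus $b\in N_m$ for infinitely many $m$, and so $b\in N$. This contradicts the choice of $T$.
\end{proof}

Let $U_n$ be the set of $x<\kappa_n$ such that $i_n(x)$ is not $n$-old. The restriction of $T_n$ to $U_n$ is branchless in $N_n$. For an unbounded chain in $T_n$ is contained in some $b_{n,\gamma}$, and all sufficiently large $x$ in this branch satisfy $\alpha(i_n(x))>i_n(\gamma)$.

Let $T_n^+$ be the tree on $\mu_n\times U_n$ consisting of $\mu_n$ disjoint copies of this restriction. Identify $(c,x)$ with the ordinal $\mu_n\cdot x+c$. Then $T_n^+$ is a branchless tree order on a subset of $\kappa_n$, and $j_n$ sends $(c,x)$ to $(c,j_n(x))$. We choose antichains $X_n\in N_n$ of $T_n^+$ such that:
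\begin{enumerate}[(1)]
\item for each $x\in U_n$ there is $c$ with $(c,x)\in X_n$;
\item if $(c,x)\in X_n$ and $j_n(x)\in U_{n+1}$, then $(c,j_n(x))\in X_{n+1}$.
\end{enumerate}

By Lemma \ref{cover}(a), each $N_n$ contains a function $f_n:U_n\to\mu_n$ which is injective on chains. Put $X_0=\{(f_0(x),x):x\in U_0\}$. Given $X_n$, the set
\[
X=\{(c,x)\in X_n:j_n(x)\in U_{n+1}\}
\]
belongs to $N_n$, and $j_n[X]$ is an antichain of $T^+_{n+1}$. By (S5), it is contained in an antichain $A\in N_{n+1}$. Put
\[
X_{n+1}=\bigl(A\cap(\mu_n\times U_{n+1})\bigr)\cup\{(\mu_n+f_{n+1}(x),x):x\in U_{n+1}\}.
\]
The two parts lie in different copies of the tree. So $X_{n+1}$ is an antichain, and (1) and (2) hold.

The sequence $\langle X_n:n<\omega\rangle$ is internal. For $c<\mu_\omega$, let
\[
A_c=\{x<\kappa_\omega:(c,i_n^{-1}(x))\in X_n\text{ for all sufficiently large }n\}.
\]
The sequence $\langle A_c:c<\mu_\omega\rangle$ can be computed from any tail of the construction, so it belongs to $N$. Each $A_c$ is an antichain of $T$, because any two of its members are represented in the same copy in some $X_n$.

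Finally, let $x<\kappa_\omega$. By Claim \ref{old}, there is $n$ such that $i_m^{-1}(x)$ is defined and lies in $U_m$ for all $m\ge n$. By (1) at stage $n$, followed by (2), we have $x\in A_c$ for some $c<\mu_n$.
\end{proof}

Lemmas \ref{cardinals} and \ref{special} give (a)--(c). By (b) and Jensen's theorem \cite{jensen}, there is a $\kappa_\omega$-Aronszajn tree in $N$. Theorem \ref{main} follows.

\begin{cor}\label{both}
If it is consistent that there are two supercompact cardinals with an inaccessible above them, then it is consistent that $\aleph_\omega$ is a strong limit and
\[
\square_{\omega_1,2}+\SATP(\aleph_1)+\SATP(\aleph_2)+\square_{\aleph_\omega,\omega}+\SATP(\aleph_{\omega+1})
\]
holds. In this model there are $\aleph_{\omega+1}$-Aronszajn trees but no $\aleph_{\omega+1}$-Souslin trees.
\end{cor}

\begin{proof}
Susice \cite[Section 4]{susice} forces $\square_{\omega_1,2}+\SATP(\aleph_1)+\SATP(\aleph_2)$ from a weakly compact cardinal. Use a weakly compact cardinal below the smaller supercompact $\mu$, and an iteration of size less than $\mu$. This preserves the large cardinal hypotheses. Then apply Theorem \ref{main} with $\theta=\aleph_3$. The first three assertions depend only on $H(\aleph_3)$, so they remain true in $N$.
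\end{proof}

\begin{remark}
By \cite{bds}, the Singular Cardinals Hypothesis must fail at $\aleph_\omega$ in this model. So the version of Rinot's question which assumes GCH is not settled here. By \cite{ss}, the width of the square at $\aleph_\omega$ cannot be reduced to $1$. We do not know whether it can be reduced to $2$.
\end{remark}

\end{document}
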